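\documentclass[11pt,a4paper]{amsart}
\usepackage[margin=26mm]{geometry}
\usepackage{amsmath,amssymb,mathtools,enumitem}
\usepackage[colorlinks=true,linkcolor=blue,citecolor=blue,urlcolor=blue]{hyperref}
\newtheorem{theorem}{Theorem}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{remark}[theorem]{Remark}
\newcommand{\R}{\mathbb R}
\newcommand{\C}{\mathbb C}
\newcommand{\Z}{\mathbb Z}
\newcommand{\G}{\mathcal G}
\newcommand{\D}{\mathcal D'}
\newcommand{\eps}{\varepsilon}
\newcommand{\ul}{\mathrm{ul}}
\newcommand{\norm}[1]{\left\|#1\right\|}
\newcommand{\mn}[2]{\|#1\|_{[#2]}}
\newcommand{\br}[1]{\langle #1\rangle}
\newcommand{\diag}{\operatorname{diag}}
\newcommand{\tr}{\operatorname{tr}}
\renewcommand{\Re}{\operatorname{Re}}
\renewcommand{\Im}{\operatorname{Im}}
\title[Sharp global well-posedness without decay]{Sharp global well-posedness for the cubic nonlinear Schr\"odinger equation with non-decaying data}
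\author{Claude}
\date{Autonomous unpublished manuscript}
\begin{document}

\begin{abstract}
We prove that the focusing and defocusing cubic nonlinear Schr\"odinger
equations on the line are globally well posed in the modulation space
$M_{\infty,p}(\R)$ for $1\le p\le2$. This range is optimal. For $p=1$ the
solutions are mild solutions and depend locally Lipschitz continuously on
the data. For $p>1$ they are given by the unique continuous extension of
this flow. We also construct global solutions, as limits of Schwartz
solutions, for all uniformly local $H^s$ data with $s>0$, and hence for all
bounded H\"older continuous data. The corresponding statement for $s=0$
fails, even for a smooth bounded datum. The main step is a bound for the
space-time transfer matrix of the Lax system along free characteristics,
which we obtain from the maximum principle in the spectral parameter.
\end{abstract}
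\maketitle

\section{Introduction}
The cubic nonlinear Schr\"odinger equation (NLS) governs the envelope of a
weakly nonlinear wave train. Such a train need not be localized or periodic.
Its mass and energy are then infinite, and the conservation laws do not
directly prevent waves from distant regions from concentrating at one point.
We study this question for
\begin{equation}\label{nls}
 i\partial_tq=-\tfrac12\partial_x^2q+\kappa|q|^2q,\qquad q(0)=q_0,
 \qquad (t,x)\in\R^2.
\end{equation}
All our results hold for both the defocusing sign $\kappa=1$ and the focusing
sign $\kappa=-1$.

Kotani, Wang, Xu and Zhang \cite{KWXZ} proved global well-posedness in
$M^5_{\infty,1}$ and global existence for $W^{5,\infty}$ data.
Klaus \cite{K26} reached $M_{\infty,1}$ for the defocusing equation. We
remove the sign restriction from his theorem and then lower the regularity
to the sharp threshold, in both the modulation scale and the H\"older scale.

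\subsection{Global well-posedness in non-decaying phase spaces}
Fix an even $\chi\in C_c^\infty((-1,1);[0,1])$ whose integer translates sum
to one. Put $D=-i\partial_x$, $\Box_k=\chi(D-k)$ and $\br k=(1+k^2)^{1/2}$.

\begin{definition}
The spaces $M_{\infty,p}$, $1\le p<\infty$, and $M^s_{\infty,1}$, $s\ge0$,
consist of the tempered distributions with finite norms
\[
 \mn fp=\Bigl(\sum_{k\in\Z}\norm{\Box_kf}_\infty^p\Bigr)^{1/p},\qquad
 \norm f_{M^s_{\infty,1}}=\sum_{k\in\Z}\br k^s\norm{\Box_kf}_\infty .
\]
A bounded subset of $M_{\infty,p}$ has \emph{uniform tails} if
$\sum_{|k|>J}\norm{\Box_kf}_\infty^p\to0$ uniformly on it as $J\to\infty$.
\end{definition}

Schwartz data have global Schwartz solutions. Our first theorem bounds these
solutions independently of their mass.

\begin{theorem}\label{t:bound}
Let $1\le p<\infty$. Every Schwartz solution of \eqref{nls} satisfies
\begin{equation}\label{bound}
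 \mn{q(t)}p\le
 \exp\Bigl(C_p(1+\mn{q_0}p)^{2p}(1+|t|)\Bigr)\mn{q_0}p .
\end{equation}
If the data range over a set with uniform tails and $t$ ranges over a
bounded interval, then the functions $q(t)$ have uniform tails.
\end{theorem}

\begin{theorem}\label{t:gwp}
\begin{enumerate}[label=\textup{(\roman*)},leftmargin=*]
\item Let $s\ge0$. Every $q_0\in M^s_{\infty,1}$ has a unique global mild
solution $q\in C(\R;M^s_{\infty,1})$. The solution map into
$C([-T,T];M^s_{\infty,1})$ is Lipschitz on bounded sets for every $T$.
\item Let $1\le p\le2$. The flow in \textup{(i)} has a unique extension to a
jointly continuous group $\Phi_t$ on $M_{\infty,p}$. It commutes with
translations and satisfies \eqref{bound}.
\item If $p\le3/2$, its trajectories belong to $C(\R;L^3_{\rm loc})$ and
solve \eqref{nls} in distributions.
\end{enumerate}
\end{theorem}

The space $M_{\infty,2}$ contains $L^2(\R)$ and all locally square
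integrable periodic functions. Thus (ii) applies to any finite sum of such
functions, with arbitrary periods.

\subsection{Data of arbitrarily small positive regularity}
Write $\norm f_\ul=\sup_y\norm f_{L^2(y,y+1)}$, and let $H^s_\ul$ be the
space with norm $\sup_y\norm{\chi(\cdot-y)f}_{H^s}$. For dyadic $N\ge2$,
let $P_N$ be the Littlewood--Paley projection to $N/2\le|\xi|\le2N$.

\begin{definition}
A set $\mathcal K$ of functions is \emph{tight} if it is bounded for
$\norm\cdot_\ul$, is bounded in $M_{\infty,p}$ for some $p<\infty$, and
\[
 \lim_{J\to\infty}\ \sup_{f\in\mathcal K}\ \sum_{N\ge J}\norm{P_Nf}_\ul^2=0.
\]
We denote the union of all tight sets by $\mathcal Q$.
\end{definition}

If $f\in H^s_\ul$, then $\norm{P_Nf}_\ul\lesssim N^{-s}$ and
$\norm{\Box_kf}_\infty\lesssim\br k^{-s}$. Hence $H^s_\ul\subset M_{\infty,p}$
when $ps>1$, and bounded subsets of $H^s_\ul$ are tight for every $s>0$. In
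particular, $\mathcal Q$ contains every bounded, uniformly H\"older
continuous function. It also contains $M_{\infty,2}$, by \eqref{HY} below.

\begin{theorem}\label{t:rough}
The Schwartz flow has a unique extension to maps
$\Phi_t:\mathcal Q\to\D(\R)$, $t\in\R$, with the following property.
If $(f_\nu)$ is tight, $f_\nu\to f$ in $\D$ and $t_\nu\to t$, then
\begin{equation}\label{stab}
 \Phi_{t_\nu}f_\nu\longrightarrow\Phi_tf\quad\text{in }\D(\R).
\end{equation}
The solution $q(t)=\Phi_tq_0$ belongs to $L^2_{\rm loc}(\R^2)$. If
$q_0\in\mathcal Q\cap M_{\infty,p}$ with $p<\infty$, then
$q\in C(\R;M_{\infty,p})$ and \eqref{bound} holds. On $M_{\infty,2}$ these
maps are those of Theorem~\ref{t:gwp}.
\end{theorem}

Thus every $q_0\in H^s_\ul$, $s>0$, has a global solution. It is a
distributional solution if $s>2/3$ and a mild solution if $s>1$. One would
like to include all bounded data, or exponents $p>2$ in
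Theorem~\ref{t:gwp}. Known examples rule out both extensions.

\begin{proposition}\label{p:sharp}
\begin{enumerate}[label=\textup{(\roman*)},leftmargin=*]
\item If $p>2$ and $t\notin\pi\Z$, the restriction of $\Phi_t$ to
$C_b^\infty(\R)$ is not continuous from the $M_{\infty,p}$ norm to $\D$.
\item There are Schwartz data, bounded by one and converging locally
uniformly to $e^{-ix^2/2}$, whose solutions have no subsequence converging
in $C([0,1];\D)$.
\end{enumerate}
\end{proposition}

\begin{remark}
For data outside $M_{\infty,3/2}$ we do not assert that
$q\in L^3_{\rm loc}$. As in \cite{HKV}, a solution then means the unique
limit of smooth solutions. The cubic terms of the approximations converge in
$\D(\R^2)$, because the linear terms do. We do not claim that the exponential
rate in \eqref{bound} is optimal.
\end{remark}

\subsection{Background and comparison}
Global well-posedness in $L^2(\R)$ and $L^2(\mathbb T)$ is due to Tsutsumi
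\cite{Ts} and Bourgain \cite{B}. Using conservation laws of the type
constructed in \cite{KT,KVZ}, Harrop-Griffiths, Killip and Vi\c san
\cite{HKV} reached $H^s(\R)$ for $s>-1/2$. Oh and Wang \cite{OW} treated
$M_{2,p}$ by combining such laws with Galilean shifts of the spectral
parameter. These theories use spatial decay or periodicity.

Dodson, Soffer and Spencer \cite{DSS} studied the Cauchy problem for bounded
data, and Klaus \cite{K23} left the spatial exponent $\infty$ open in his
global theory for modulation spaces. Chaichenets, Hundertmark, Kunstmann and
Pattakos \cite{CHKP} considered the local problem in
$H^s(\R)+H^s(\mathbb T)$ and noted that $M_{\infty,2}$ was not covered by the
existing results. Klaus and Kunstmann \cite{KK} obtained global defocusing
solutions in $H^1(\R)+H^s(\mathbb T)$ for $s>3/2$.

The closest works are \cite{KWXZ} and \cite{K26}. The first reconstructs the
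solution from Weyl functions on a contour approaching the real axis. It needs
five derivatives, and it also treats the higher flows of the hierarchy, which
we do not consider. The second proves Theorem~\ref{t:gwp}(i) for $\kappa=1$
by estimating the flux of a positive conserved density. As explained there,
that argument does not apply for $\kappa=-1$. To our knowledge, the focusing
case of Theorem~\ref{t:gwp}(i) for $s<5$ is new, as are
Theorems~\ref{t:bound} and~\ref{t:gwp} for $p>1$ and Theorem~\ref{t:rough}.

We borrow several tools. The diagonal Green matrix and its use for local
smoothing come from \cite{KVZ,HKV}. The identity \eqref{density} and a
decomposition of $q$ into nonlinear frequency components appear in
\cite{K26}. Our uniqueness argument uses the factorization of the transfer
matrix into Weyl matrices that underlies \cite{KWXZ}. The contour argument in
Section~\ref{s:def} is in the spirit of the Combes--Thomas estimate
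\cite{CT}.

\subsection{Proof strategy and organization}
A free wave of frequency $k$ reaches $(t,x)$ from $(0,x-kt)$. We show that the
transfer matrix between these two points has norm at most $e^{C(1+|t|)}$ for
spectral parameters near $k$. To do so, we measure the growth of the Jost
solutions on two horizontal lines in the spectral plane. By subharmonicity,
the growth on the upper line exceeds that on the lower line by a bounded
amount. By the symmetry on the real axis, the growth on the lower line is at
most half of that on the upper line, again up to a bounded amount. These two
inequalities bound both quantities, and neither involves the size of $q(t)$.

Section~\ref{s:weyl} collects the spectral preliminaries, and
Section~\ref{s:prop} proves the transfer matrix bound. In
Section~\ref{s:apriori} we use it to carry each frequency block back to time
zero, which gives Theorem~\ref{t:bound}. Section~\ref{s:flow} constructs the
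flow. Liouville's theorem determines the limit of Schwartz solutions up to a
phase, and a local smoothing estimate determines the phase.

\section{Weyl functions and transfer matrices}\label{s:weyl}
We fix $1\le p<\infty$ and write $\zeta=\xi+i\eta$. Until
Section~\ref{s:flow}, constants $C$ depend only on $p$. Vectors carry the
Euclidean norm and matrices the operator norm.

\subsection{Modulation-space estimates}
For $\lambda\ge1$ and $|\eta|\ge1$ put
\[
 f^\lambda(x)=\lambda^{-1}f(x/\lambda),\qquad
 R_\zeta=(\partial_x-i\zeta)^{-1},\qquad
 \mu_f(\xi)=\sum_k\frac{\norm{\Box_kf}_\infty}{\br{\xi-k}} .
\]
If $q$ solves \eqref{nls}, so does $q(t/\lambda^2)^\lambda$. Note that
$\mu_f(\xi)\le C\br{\xi-k}\mu_f(k)$.

\begin{lemma}\label{l:mod}
We have
\begin{gather}
 \mn{fg}p\le C\mn fp\mn g1,\qquad
 \norm{\Box_kR_\zeta f}_\infty\le C|\zeta-k|^{-1}\norm{\Box_kf}_\infty,
 \label{prod}\\
 \mn{f^\lambda}p\le C\lambda^{-1/p}\mn fp,\qquad
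 \mn fp\le C\lambda^2\mn{f^\lambda}p,\label{scale}\\
 \Bigl|\int_y^xf\Bigr|\le C(1+|x-y|)\mn fp,\qquad
 \norm{\mu_f}_{L^{2p}(\R)}+\norm{\mu_f}_{\ell^{2p}(\Z)}\le C\mn fp,
 \label{mu}\\
 \norm{\mu_f^2}_{\ell^p(|j|>2J)}\le
 C\Bigl(\sum_{|k|>J}\norm{\Box_kf}_\infty^p\Bigr)^{2/p}+CJ^{-1/p}\mn fp^2,
 \label{mutail}\\
 \sup_y\norm f_{L^{p'}(y,y+1)}\le C\mn fp\qquad(p\le2).\label{HY}
\end{gather}
For fixed $\lambda$, scaling and its inverse preserve uniform tails.
\end{lemma}

\begin{proof}
The product estimate is Young's inequality for the blocks. The symbol of
$R_\zeta$ and its first two derivatives are $O(|\zeta-k|^{-1})$ near $k$,
which gives the second estimate in \eqref{prod}. A block of $f^\lambda$
involves $O(\lambda)$ blocks of $f$, and a block of $f$ involves $O(1)$ blocks
of $f^\lambda$. This and H\"older's inequality give the assertions about
scaling.

The integral of $\Box_kf$ over $[y,x]$ is at most
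$C(1+|x-y|)\br k^{-1}\norm{\Box_kf}_\infty$. Since
$\br\cdot^{-1}\in\ell^r$ for all $r>1$, the inequalities of H\"older and Young
give \eqref{mu}. For \eqref{mutail}, observe that the blocks with $|k|\le J$
contribute at most $CJ^{1-1/p}|j|^{-1}\mn fp$ to $\mu_f(j)$.
Finally, take a Schwartz function $\varphi$ with $\widehat\varphi$ compactly
supported and $|\varphi|\ge1$ on $[0,1]$. The Fourier transform of
$\varphi(\cdot-y)\Box_kf$ is supported near $k$ and bounded by
$C\norm{\Box_kf}_\infty$. The Hausdorff--Young inequality gives \eqref{HY}.
\end{proof}

Closed balls of $M_{\infty,p}$ are compact and metrizable in the topology of
$\D$. On such a ball, convergence in $\D$ is equivalent to locally uniform
convergence of each block. The norm and its tails are lower semicontinuous
for this convergence.

\subsection{The Lax system}
Let $q$ be a Schwartz solution and $\sigma_3=\diag(1,-1)$. Equation
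\eqref{nls} is the compatibility condition for
\begin{equation}\label{lax}
 \psi_x=\begin{pmatrix}\frac{i\zeta}2&q\\
 \kappa\bar q&-\frac{i\zeta}2\end{pmatrix}\psi,\qquad
 \psi_t=\begin{pmatrix}
 -\frac{i\zeta^2}4-\frac{i\kappa}2|q|^2&\frac i2q_x-\frac\zeta2q\\[1mm]
 -\kappa\bigl(\frac i2\bar q_x+\frac\zeta2\bar q\bigr)&
 \frac{i\zeta^2}4+\frac{i\kappa}2|q|^2\end{pmatrix}\psi .
\end{equation}
For points $X,X'\in\R^2$, the transfer matrix $Y(X,X';\zeta)$ maps $\psi(X')$
to $\psi(X)$ for every solution $\psi$. It is entire, has determinant one,
and satisfies
\begin{equation}\label{sym}
 Y(\bar\zeta)=S\,\overline{Y(\zeta)}\,S^{-1},\qquad
 S=\begin{pmatrix}0&1\\ \kappa&0\end{pmatrix}.
\end{equation}
Thus $\norm{Y^{-1}}=\norm Y$. For real $\zeta$ it lies in $SU(2)$ if
$\kappa=-1$ and in $SU(1,1)$ if $\kappa=1$. In a horizontal strip the
Hermitian parts of the matrices in \eqref{lax} are $O(1+|\xi|)$, so
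$\log\norm Y=O(1+|\xi|)$ there. The constant depends on the solution, and we
use this crude bound only to justify maximum principles and contour shifts.

Put $\theta(X,\zeta)=\zeta x/2-\zeta^2t/4$ for $X=(t,x)$, so that
$\Im\theta=\eta(x-\xi t)/2$. We recall the standard properties of the Jost
solutions \cite{FT,ZS}. For $\eta\ge0$, system \eqref{lax} has solutions
$\psi_\pm$ with
\[
 e^{-i\theta}\psi_+\to(1,0)^T\quad(x\to+\infty),\qquad
 e^{i\theta}\psi_-\to(0,1)^T\quad(x\to-\infty).
\]
The normalized solutions $e^{\mp i\theta}\psi_\pm$ are analytic for $\eta>0$
and are continuous and bounded for $\eta\ge0$. They differ from the displayed
vectors by $O(|\zeta|^{-1})$, uniformly in $x$ and locally uniformly in $t$.
The Wronskian $a(\zeta)=\det(\psi_+,\psi_-)$ does not depend on $X$.

Set $m=\psi_{-,1}/\psi_{-,2}$ and $n=\psi_{+,2}/\psi_{+,1}$. Where
$a(\zeta)\ne0$, define the diagonal Green matrix by
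$\G\psi_\pm=\pm\psi_\pm$, that is,
\begin{equation}\label{green}
 \G(X,\zeta)=\frac1{1-mn}\begin{pmatrix}1+mn&-2m\\2n&-1-mn\end{pmatrix}.
\end{equation}
We extend these functions to the lower half-plane by
$m(\bar\zeta)=\kappa\overline{n(\zeta)}$,
$n(\bar\zeta)=\kappa\overline{m(\zeta)}$ and
$\G(\bar\zeta)=-S\overline{\G(\zeta)}S^{-1}$. In both half-planes,
\eqref{green} holds, $\G=\sigma_3+O(|\zeta|^{-1})$, and
\begin{equation}\label{conj}
 \G(X)=Y(X,X')\,\G(X')\,Y(X,X')^{-1},\qquad
 m_x=i\zeta m+q-\kappa\bar qm^2 .
\end{equation}
The spatial equation also gives, for $\eta\ge0$,
\begin{equation}\label{flux}
\begin{aligned}
 \partial_x(|\psi_{-,2}|^2-\kappa|\psi_{-,1}|^2)
 &=\eta(|\psi_{-,2}|^2+\kappa|\psi_{-,1}|^2),\\
 \partial_x(|\psi_{+,1}|^2-\kappa|\psi_{+,2}|^2)
 &=-\eta(|\psi_{+,1}|^2+\kappa|\psi_{+,2}|^2).
\end{aligned}
\end{equation}

\subsection{Small potentials}
\begin{lemma}\label{l:small}
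There is $\eps=\eps(p)>0$ such that the following holds if
$\mn fp\le\eps$ and $|\eta|\ge1$.
\begin{enumerate}[label=\textup{(\roman*)},leftmargin=*]
\item The equation $m=R_\zeta(f-\kappa\bar fm^2)$ has a unique small solution
$m[f]\in M_{\infty,1}$. It satisfies $\norm m_\infty\le1/4$ and
\[
 \mn m1\le C\min\{\mu_f(\xi),|\eta|^{-1/p}\},\qquad
 \mn{m-R_\zeta f}1\le C\mu_f(\xi)^2.
\]
For one fixed $\zeta$, the function $m[f]$ determines $f$.
\item If $\mn{f_\nu}p\le\eps$ and $f_\nu\to f$ in $\D$, then $m[f_\nu]$ and
$\int_0^x\bar f_\nu m[f_\nu]$ converge locally uniformly in $x$ to the
corresponding functions of $f$.
\item If $f$ is Schwartz, then $m[f]$ is the Weyl function defined above,
$a\ne0$ for $\eta\ge1$, and, uniformly in $x$,
\begin{equation}\label{expand}
 \G=\sigma_3+2\begin{pmatrix}0&-R_\zeta f\\
 \kappa R_{-\zeta}\bar f&0\end{pmatrix}+O(\mu_f(\xi)^2).
\end{equation}
For $\eta\ge1$ and $y,y'\in\R$,
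\begin{equation}\label{growth}
 \mp\log\frac{|\psi_\pm(y)|}{|\psi_\pm(y')|}
 =\frac\eta2(1+r)(y-y')+r',\qquad
 |r|\le\min\{\tfrac12,C\mu_f(\xi)^2\},\quad|r'|\le1 .
\end{equation}
\end{enumerate}
\end{lemma}

\begin{proof}
By \eqref{prod}, $\mn{R_\zeta g}1\le C\min\{\mu_g(\xi),|\eta|^{-1/p}\mn gp\}$.
The equation is therefore a contraction on a ball of $M_{\infty,1}$, and the
estimates follow. If $m[f]=m[\tilde f]=m$, then $g=f-\tilde f$ satisfies
$g=\kappa\bar gm^2$, so $g=0$ by \eqref{prod}.

The operator $R_\zeta$ maps bounded subsets of $M_{\infty,p}$ to sets with
uniform tails in $M_{\infty,1}$. If one factor converges in $\D$ within a ball
of $M_{\infty,p}$, and the other converges in $\D$ with uniform tails in
$M_{\infty,1}$, then the product converges in $\D$. Indeed, up to a uniformly
small error, each block of the product involves finitely many blocks of the
factors. Hence each Picard iterate converges as $\nu\to\infty$, and so does
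the fixed point. The series used for the primitive in \eqref{mu} has
uniformly small tails. This proves (ii).

For Schwartz $f$ and $\eta\ge1$, the vector
$(m[f],1)^T\exp\bigl(-i\zeta x/2+\kappa\int_{-\infty}^x\bar fm[f]\bigr)$
solves the spatial equation and has the asymptotics of $\psi_-$ at $t=0$.
The solution $\psi_+$ is obtained from $m[f](\bar\zeta)$ in the same way.
Since $|mn|<1$, we have $a\ne0$. Now \eqref{expand} follows from
\eqref{green}, and \eqref{growth} follows from \eqref{flux}.
\end{proof}

We may decrease $\eps$ finitely many times below.

\section{The propagation estimate}\label{s:prop}
In this section $q$ is a Schwartz solution with $\mn{q_0}p\le\eps$, and
$\mu=\mu_{q_0}$. Fix $T\ge1$ and $X=(t,x)$ with $|t|\le T$. For $k\in\R$ put
\[
 X_k=(0,x-kt),\qquad Y_k(\zeta)=Y(X,X_k;\zeta).
\]
The letter $\Lambda$ denotes a quantity of the form $e^{CT}$, which may
change from line to line.

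\begin{proposition}\label{p:prop}
For $k\in\R$ and $|\eta|\le1$,
\begin{equation}\label{key}
 \norm{Y_k(\zeta)}\le\exp\bigl(CT(1+|\xi-k|)\bigr).
\end{equation}
\end{proposition}

\subsection{Comparison of two heights}
We first introduce normalizing matrices $B_k$. If $\kappa=-1$, put $B_k=I$.
If $\kappa=1$, then \eqref{flux} gives $|m|,|n|<1$ for $\eta\ge0$, at all
times. In this case put
\[
 n_k=n(X,k+i),\qquad
 B_k=\frac1{\sqrt{1-|n_k|^2}}
 \begin{pmatrix}1&-\bar n_k\\-n_k&1\end{pmatrix}\in SU(1,1).
\]
Multiplying $\psi_\pm$ by a matrix in $SU(1,1)$ moves $m$ and $\bar n$ by the
same automorphism of the disc, and $B_k$ moves $\bar n_k$ to $0$. Let $d$ be
the distance of the metric $2|dw|/(1-|w|^2)$. By the Schwarz--Pick lemma,
\begin{equation}\label{B}
 \norm{B_k}=e^{d(0,n_k)/2},\qquad
 \norm{B_kB_l^{-1}}=e^{d(n_k,n_l)/2}\le1+|k-l| .
\end{equation}

For both signs and $\eta\ge1$, define
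\[
 A_\pm(\zeta)=\log\frac{|B_\xi\psi_\pm(X,\zeta)|}{|\psi_\pm(X_\xi,\zeta)|},
 \qquad
 \Sigma(\eta)=\max\Bigl\{0,\ \sup_{\xi,\pm}A_\pm(\xi+i\eta)\Bigr\}.
\]
The number $\Sigma(\eta)$ is finite. Indeed, $\Im\theta$ takes the same value
at $X$ and $X_\xi$, and the normalized Jost solutions are bounded. At time
zero their large components are at least $e^{-\norm{q_0}_{L^1}}$ in modulus,
by the formula in the proof of Lemma~\ref{l:small}. The matrices $B_\xi$ are
bounded because $n_\xi\to0$ as $|\xi|\to\infty$.

By \eqref{growth} and \eqref{B}, for $1\le\eta\le8$ and $k\in\R$,
\begin{multline}\label{base}
 \left|\log\frac{|B_k\psi_\pm(X,\zeta)|}{|\psi_\pm(X_k,\zeta)|}
 \pm\frac\eta2(k-\xi)t-A_\pm(\zeta)\right|\\
 \le C+\log(1+|\xi-k|)+CT\mu(\xi)^2|\xi-k| .
\end{multline}
The vectors $\psi_\pm(X_k)$ are uniformly transversal by
Lemma~\ref{l:small}. Consequently,
\begin{equation}\label{lines}
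 \norm{B_kY_k(\zeta)}\le\exp\bigl(\Sigma(\eta)+CT(1+|\xi-k|)\bigr),
 \qquad1\le\eta\le8 .
\end{equation}

\begin{lemma}\label{l:up}
$\Sigma(8)\le\Sigma(1)+CT$.
\end{lemma}

\begin{proof}
Fix $k$. The function
\[
 u(\zeta)=\log\frac{|B_k\psi_-(X,\zeta)|}{|\psi_{-,2}(X_k,\zeta)|}
 -\frac\eta2(k-\xi)t
\]
is continuous and bounded above for $\eta\ge1$, and it is subharmonic for
$\eta>1$. Hence $u(k+8i)$ is at most the Poisson integral of its values on
$\eta=1$. By \eqref{base},
\[
 A_-(k+8i)\le\Sigma(1)+C+CT\int_\R
 \frac{\mu(\xi)^2|\xi-k|}{49+(\xi-k)^2}\,d\xi .
\]
The last integral is bounded by H\"older's inequality, since
$\norm{\mu^2}_{L^p}\le C$ and $p<\infty$. The proof for $A_+$ uses
$\psi_{+,1}$ in the same way.
\end{proof}

\begin{lemma}\label{l:down}
$\Sigma(1)\le\frac12\Sigma(8)+CT$.
\end{lemma}

\begin{proof}[Proof in the focusing case]
The function $e^{-T(\zeta-k)^2}Y_k(\zeta)$ is analytic and bounded for
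$0\le\eta\le8$. Its norm is at most one on $\eta=0$, where $Y_k$ is unitary.
On $\eta=8$ it is at most $e^{\Sigma(8)+CT}$, by \eqref{lines}. The three
lines theorem gives
\[
 A_\pm(k+i)\le\log\norm{Y_k(k+i)}\le\tfrac18\Sigma(8)+CT.\qedhere
\]
\end{proof}

\subsection{The defocusing case}\label{s:def}
Now $Y_k$ need not be bounded on the real axis, and we use the positivity of
the spectral density instead. Since $|m|,|n|<1$, the matrix $\G$ is bounded
and continuous in each closed half-plane. For $\eta\ge0$, let $H$ be the
Hermitian part of $\G\sigma_3$. With
$W=\left(\begin{smallmatrix}0&m\\n&0\end{smallmatrix}\right)$ we have
$\G\sigma_3=(I+W)(I-W)^{-1}$. Therefore
\begin{equation}\label{H}
 H\ge0,\qquad\tr H=2\Re\frac{1+mn}{1-mn},\qquad
 \det H=1-\delta^2,\quad\delta=\left|\frac{m-\bar n}{1-mn}\right| .
\end{equation}
The matrix $H$ is the Poisson integral of its boundary values. Multiplying
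$\psi_\pm$ by $B\in SU(1,1)$ replaces $H$ by $BHB^*$ and preserves $\delta$.
In particular,
\begin{equation}\label{trace}
 \tr\bigl(B_kH(X,k+i)B_k^*\bigr)=2 .
\end{equation}
On the real axis, $\G(\xi-i0)=\sigma_3\G(\xi+i0)^*\sigma_3$. Hence, with
$Y=Y(X,X';\xi)$,
\begin{equation}\label{jump}
 \tfrac12\bigl(\G(\xi+i0)+\G(\xi-i0)\bigr)=H(\xi)\sigma_3,\qquad
 H(X,\xi)=YH(X',\xi)Y^* .
\end{equation}

\begin{proof}[Proof of Lemma~\ref{l:down} in the defocusing case]
Fix $k$ and a sign $\pm$. Put $L=\Sigma(8)/2$ and $X'=(0,x-kt\mp L)$, and
define, off the real axis,
\[
 F(\zeta)=\tfrac12B_kY(X,X';\zeta)
 \bigl(I\pm\operatorname{sgn}(\eta)\,\G(X',\zeta)\bigr).
\]
Then $\norm{F(\bar\zeta)}=\norm{F(\zeta)}$. For $\eta\ge1$, the matrix
$\frac12(I\pm\G(X'))$ is a projection of bounded norm onto $\psi_\pm(X')$.
Thus $\norm F$ is comparable to $|B_k\psi_\pm(X)|/|\psi_\pm(X')|$. From
\eqref{growth} and \eqref{lines} we obtain
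\begin{align*}
 \norm{F(\xi\pm8i)}&\le\exp\bigl(\Sigma(8)-2L+CT(1+|\xi-k|)\bigr)
 =\exp\bigl(CT(1+|\xi-k|)\bigr),\\
 \norm{F(k+i)}&\ge\exp\bigl(A_\pm(k+i)-\tfrac34L-1\bigr),
\end{align*}
where the first estimate holds on both lines. By \eqref{jump}, the jump of
$F$ across $\R$ is $\pm B_kY(X,X')H(X')\sigma_3$. Writing
$H(X')=H(X')^{1/2}H(X')^{1/2}$, we bound its norm by
\[
 \bigl(\tr B_kH(X,\xi)B_k^*\bigr)^{1/2}\bigl(\tr H(X',\xi)\bigr)^{1/2}.
\]
The integral of this bound against $\br{\xi-k}^{-2}d\xi$ is at most $C$. This
follows from the Cauchy--Schwarz inequality, the Poisson formula at $k+i$,
\eqref{trace} and Lemma~\ref{l:small}.

Integrate $e^{-T(\zeta-k)^2}F(\zeta)/(\zeta-k-i)$ around the strips
$0<\eta<8$ and $-8<\eta<0$, and add the results. Cauchy's formula and the
preceding bounds give $\norm{F(k+i)}\le\Lambda$. Therefore
$A_\pm(k+i)\le\frac38\Sigma(8)+CT$.
\end{proof}

\subsection{Proof of the propagation estimate}
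We shall use the entire partition of unity
\[
 \phi_k(\zeta)=\sqrt{T/\pi}\int_{k-1/2}^{k+1/2}e^{-T(\zeta-s)^2}\,ds,
 \qquad\sum_{k\in\Z}\phi_k=1 .
\]
These functions are positive on $\R$, and
$\int_{k-1/2}^{k+1/2}\phi_k\ge1/C$. For $|\eta|\le1$ we have
$|\phi_k|\le\exp(CT-T(\xi-k)^2/2)$. For any fixed constant $C$, it follows
that
\begin{equation}\label{phi}
 |\phi_k(\zeta)|\exp\bigl(CT(1+|\xi-k|)\bigr)\le\Lambda e^{-3|\xi-k|},
 \qquad|\eta|\le1 .
\end{equation}

\begin{proof}[Proof of Proposition~\ref{p:prop}]
Lemmas~\ref{l:up} and~\ref{l:down} give $\Sigma(1)\le CT$. By \eqref{lines}
and \eqref{sym}, the matrix $Z_k=B_kY_k$ satisfies the bound in \eqref{key} on
$\eta=\pm1$. The maximum principle for $e^{-T(\zeta-\xi_1)^2}Z_k(\zeta)$, with
$\xi_1\in\R$ arbitrary, extends this bound to $|\eta|\le1$. This completes
the focusing case. For $\kappa=1$ it remains to prove that
$\norm{B_k}\le\Lambda$. We show that the holomorphic function $m(X,\cdot)$ is
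close to the antiholomorphic function $\bar n(X,\cdot)$ at large heights,
which forces both to vary slowly.

Fix $\zeta_1=\xi_1+i\eta_1$ with $\eta_1\ge2$, and let
$w(\zeta)=\pi^{-1}\eta_1/((\zeta-\xi_1)^2+\eta_1^2)$. For $k\in\Z$ put
\[
 w_k=\int_\R w\phi_k\,d\xi,\qquad
 H_k=\int_\R w\phi_kH(X,\xi)\,d\xi,\qquad
 M_k=\int_\R w\phi_kZ_kZ_k^*\,d\xi .
\]
Then $\sum w_k=1$, $\sum H_k=H(X,\zeta_1)$ and $w_k\asymp w(k)$. Moreover,
$|w(\zeta)|\le Cw_k\br{\xi-k}^2$ for $|\eta|\le1$. By \eqref{jump},
\[
 B_kH_kB_k^*-M_k=\frac12\sum_\pm\int_\R w\phi_kZ_k
 \bigl(\G(X_k,\xi\pm i0)-\sigma_3\bigr)\sigma_3Z_k^*\,d\xi .
\]
Continue $Z_k(\xi)^*$ analytically as $Z_k(\bar\zeta)^*$ and shift the two
contours to $\eta=\pm1$. There $\G(X_k)-\sigma_3=O(\mu(\xi))$, so \eqref{phi}
gives $\norm{B_kH_kB_k^*-M_k}\le\Lambda w_k\mu(k)$. Since
$\norm{Z_k^{-1}}=\norm{Z_k}\le\Lambda$ on $[k-\frac12,k+\frac12]$, we also
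have $M_k\ge\Lambda^{-1}w_kI$. Thus
\[
 B_kH_kB_k^*\ge(1-\Lambda\mu(k))M_k .
\]
By Minkowski's determinant inequality, $\sqrt{\det}$ is superadditive on
nonnegative $2\times2$ matrices. Since $\det Z_k=1$, it gives
$\sqrt{\det M_k}\ge w_k$. A second application, followed by H\"older's
inequality and \eqref{mu}, gives
\[
 \sqrt{\det H(X,\zeta_1)}\ge\sum_k(1-\Lambda\mu(k))w_k
 \ge1-\Lambda\eta_1^{-1/(2p)} .
\]
By \eqref{H}, $\delta(X,\zeta)\le\Lambda\eta^{-1/(4p)}$ for $\eta\ge2$.

Now let $\eta_1\ge4$, and apply to $m$ and $\bar n$ an automorphism of the disc
that sends $\bar n(\zeta_1)$ to $0$. The transformed functions satisfy
$|m-\bar n|\le2\delta$. The function $m-\bar n$ is harmonic, and its
$\bar\zeta$ derivative is $-\overline{\partial_\zeta n}$. The gradient
estimate on $|\zeta-\zeta_1|\le\eta_1/2$ therefore bounds
$|\partial_\zeta n(\zeta_1)|$ by $\Lambda\eta_1^{-1-1/(4p)}$. Undoing the
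automorphism and using also the Schwarz--Pick lemma, we obtain
\[
 \frac{2|\partial_\zeta n|}{1-|n|^2}\le
 \frac1\eta\min\{1,\Lambda\eta^{-1/(4p)}\},\qquad\eta\ge1 .
\]
Integrate from $k+i$ to $k+i\infty$, where $n=0$. This gives
$d(0,n_k)\le C(1+\log\Lambda)\le CT$, and \eqref{B} completes the proof.
\end{proof}

\section{A priori bounds in modulation spaces}\label{s:apriori}

\subsection{Transport of frequency blocks}
We keep the hypotheses and notation of Section~\ref{s:prop}. Since $a$ is
conserved, $\G(X,\cdot)$ is analytic for $|\eta|\ge1$, whatever the size of
$q(t)$. Let $\Gamma$ be the positively oriented boundary of the strip
$|\eta|<1$. For $k\in\Z$ define
\[
 K_k=\phi_kY_k\bigl(\G(X_k)-\sigma_3\bigr)Y_k^{-1}\quad\text{on }\Gamma,
 \qquad
 c_k=\mu(k)^2+\sum_le^{-|k-l|}\norm{\Box_lq_0}_\infty .
\]
By \eqref{mu}, $\norm c_{\ell^p}\le C\mn{q_0}p$.

\begin{lemma}\label{l:transport}
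Let $h$ be analytic on $|\eta|\le1$. If $h=O(\br\xi^{-1})$ there, then
\begin{equation}\label{transport}
 \int_\Gamma h\,(\G(X)-\sigma_3)\,d\zeta=\sum_k\int_\Gamma hK_k\,d\zeta .
\end{equation}
If $|h(\zeta)|\le e^{|\xi-k|}$ on the strip, then
$\norm{\int_\Gamma hK_k\,d\zeta}\le\Lambda c_k$.
\end{lemma}

\begin{proof}
By \eqref{conj}, the difference between $\phi_k(\G(X)-\sigma_3)$ and $K_k$ is
$\phi_k(Y_k\sigma_3Y_k^{-1}-\sigma_3)$. This function is entire and decays
rapidly in the strip, so Cauchy's theorem gives \eqref{transport}.

By \eqref{key} and \eqref{phi}, each entry of $hK_k$ is a sum of entries of
$\G(X_k)-\sigma_3$ multiplied by functions $g$ that are analytic on the strip
and satisfy $|g|\le\Lambda e^{-2|\xi-k|}$. Insert \eqref{expand}. The
remainder contributes at most $\Lambda\mu(k)^2$. For the linear terms,
Cauchy's formula on the Fourier side gives
\begin{equation}\label{residue}
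 \int_\Gamma g(\zeta)R_\zeta f\,d\zeta=-2\pi g(D)f,\qquad
 \int_\Gamma g(\zeta)R_{-\zeta}\bar f\,d\zeta=2\pi g(-D)\bar f .
\end{equation}
Cauchy's estimates bound $g$ and its first two derivatives by
$\Lambda e^{-2|l-k|}$ on $[l-2,l+2]$. Hence, for $f=q_0$, both expressions in
\eqref{residue} are bounded by
$\Lambda\sum_le^{-|k-l|}\norm{\Box_lq_0}_\infty$.
\end{proof}

\subsection{Proof of the a priori bound}
\begin{proof}[Proof of Theorem~\ref{t:bound}]
Assume first that $\mn{q_0}p\le\eps$ and $|t|\le T$, where $T\ge1$. Let
$\lambda\ge1$ and $v=q(t)^\lambda$, and suppose that $\mn vp\le\eps$. The Green
matrix of $v$ is $\G[v](\lambda x,\zeta)=\G(t,x,\lambda\zeta)$. By
\eqref{expand} and \eqref{residue}, for $j\in\Z$,
\[
 4\pi\bigl(e^{-(D-j)^2}v\bigr)(\lambda x)
 =\int_\Gamma e^{-(\zeta-j)^2}\G_{12}(t,x,\lambda\zeta)\,d\zeta
 +O(\mu_v(j)^2).
\]
Change variables and move the contour from $\lambda\Gamma$ back to $\Gamma$.
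The integral becomes
$\lambda^{-1}\int_\Gamma e^{-(\zeta/\lambda-j)^2}\G_{12}(t,x,\zeta)\,d\zeta$.
On the strip,
$|e^{-(\zeta/\lambda-j)^2}|\le Ce^{-|k/\lambda-j|}e^{|\xi-k|}$ for every $k$.
We apply Lemma~\ref{l:transport} and use
$\norm{\Box_jv}_\infty\le C\|e^{-(D-j)^2}v\|_\infty$ to obtain
\begin{equation}\label{envelope}
 \norm{\Box_jv}_\infty\le
 \frac\Lambda\lambda\sum_ke^{-|k/\lambda-j|}c_k+C\mu_v(j)^2 .
\end{equation}
The kernel $\lambda^{-1}e^{-|k/\lambda-j|}$ has norm $O(1)$ on $\ell^\infty$
and $O(\lambda^{-1})$ on $\ell^1$, hence $O(\lambda^{-1/p})$ on $\ell^p$. Thus
\[
 \mn vp\le\Lambda\lambda^{-1/p}\mn{q_0}p+C\mn vp^2
 \qquad\text{whenever }\mn vp\le\eps .
\]
Take $\eps$ so small that $C\eps\le1/2$, and choose $\lambda=(4\Lambda)^p$.
After enlarging $\Lambda$, \eqref{scale} gives $\mn{q_0^\lambda}p\le\eps/2$.
The norm $\mn{q(t)^\lambda}p$ is continuous in $t$, so a continuity argument
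yields
\[
 \mn{q(t)^\lambda}p\le2\Lambda\lambda^{-1/p}\mn{q_0}p\le\eps/2,
 \qquad|t|\le T.
\]
By \eqref{scale}, $\mn{q(t)}p\le e^{CT}\mn{q_0}p$.

If the data have uniform tails, then so does $(c_k)$, by \eqref{mutail}. Let
$\tau(J)$ be the supremum, over the data and $|t|\le T$, of the
$\ell^p(|j|>J)$ norm of $\norm{\Box_jv}_\infty$. From \eqref{envelope} and
\eqref{mutail},
\[
 \tau(2J)\le o(1)+C\tau(J)^2\le o(1)+\tfrac12\tau(J)\qquad(J\to\infty).
\]
Hence $\tau(J)\to0$.

For data of norm at most $R$, first rescale by $\lambda_0=C(1+R)^p$. This
makes the data small and replaces $t$ by $\lambda_0^2t$. The preceding
estimates and \eqref{scale} prove the theorem.
\end{proof}

\section{Construction of the global flow}\label{s:flow}
Fix a tight set $\mathcal K$ of Schwartz data and a bounded time interval. By
Theorem~\ref{t:bound} and \eqref{scale}, after a dyadic rescaling we may
assume that this interval lies in $[-T,T]$, where $T\ge1$, and that
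\begin{equation}\label{allsmall}
 \norm{q_0}_\ul\le\eps,\qquad\sup_{|t|\le T}\mn{q(t)}p\le\eps
 \qquad(q_0\in\mathcal K).
\end{equation}
Here we used $\norm{f^\lambda}_\ul\le\lambda^{-1/2}\norm f_\ul$, which also
shows that the rescaled set is tight. We work under \eqref{allsmall} until
the end of Section~\ref{s:unique}. Constants may now depend on $T$ and
$\mathcal K$.

\subsection{Local smoothing}
\begin{lemma}\label{l:smooth}
The functions
\[
 \mathcal E(\xi)=\int_{-T}^T\int_{-1}^1|m(t,x,\xi+2i)|^2\,dx\,dt
\]
are uniformly bounded, and $\int_{|\xi|>R}\mathcal E\,d\xi\to0$ as
$R\to\infty$, uniformly on $\mathcal K$.
\end{lemma}

\begin{proof}
Boundedness follows from $|m|\le1/4$. Put
$b(y,\xi)=\sum_\pm|m(0,y,\xi\pm i)|^2$. We claim that, for large dyadic $N$,
\begin{equation}\label{initial}
 \sup_{y_0}\int_{y_0}^{y_0+1}\!\!\int_{N/2\le|\xi|\le4N}b\,d\xi\,dy
 \le C\omega_N,\qquad
 \omega_N=\frac1N+\sum_{N/16\le M\le16N}\norm{P_Mq_0}_\ul^2 .
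\end{equation}
For $|\eta|=1$, the kernel of $R_\zeta$ is bounded by $e^{-|y-y'|}$. The
Cauchy--Schwarz inequality gives
\[
 |R_\zeta(\bar q_0m^2)(y)|^2\le
 C\eps^2\int e^{-|y-y'|}|m(y')|^2\,dy' .
\]
For the weight $\rho=e^{-|y-y_0|/2}$, the Riccati equation therefore implies
$\norm m_{L^2(\rho)}\le2\norm{R_\zeta q_0}_{L^2(\rho)}$. Write
$q_0=f_1+f_2$, where $f_1=\sum_{N/16\le M\le16N}P_Mq_0$. Plancherel's theorem
in $\xi$ gives $\int|R_{\xi\pm i}f_1(y)|^2d\xi\le C\norm{f_1}_\ul^2$.
For $N/2\le|\xi|\le4N$, the map $q_0\mapsto R_{\xi\pm i}f_2$ has a symbol of
the form $N^{-1}\beta(\cdot/N)$, with $\beta$ bounded in $H^1(\R)$. Its kernel
has $L^1$ norm $O(N^{-1})$, so $\norm{R_{\xi\pm i}f_2}_\ul\le C/N$. This
proves \eqref{initial}.

For $\eta=2$, Cauchy's formula and \eqref{transport} give
\[
 \G(X,\zeta)-\sigma_3=\frac1{2\pi i}\sum_k\int_\Gamma
 \frac{K_k(z)}{\zeta-z}\,dz .
\]
By \eqref{key}, \eqref{phi} and \eqref{green},
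$\norm{K_k(\xi\pm i)}\le Ce^{-|\xi-k|}b(x-kt,\xi)^{1/2}$. Fix a large dyadic
$J$. The terms with $|k|<J$ contribute $O(J/|\xi|)$ when $|\xi|>2J$. For the
other terms we use that the Cauchy integral is bounded from $L^2(\Gamma)$ to
$L^2(\R+2i)$. Since $|m|\le C\norm{\G-\sigma_3}$, for $R>2J$ we obtain
\[
 \int_{|\xi|>R}|m(X,\xi+2i)|^2d\xi\le\frac{CJ^2}R
 +C\sum_{|k|\ge J}\int_\R e^{-|\xi-k|}b(x-kt,\xi)\,d\xi .
\]
If $N\le|k|<2N$ and $|x|\le1$, then
\[
 \int_{-T}^Tb(x-kt,\xi)\,dt\le\frac1N\int_{|y|\le3NT}b(y,\xi)\,dy .
\]
Sum over these $k$ and apply \eqref{initial}. The frequencies outside
$N/2\le|\xi|\le4N$ contribute $O(e^{-N/4})$. Hence
\[
 \int_{|\xi|>R}\mathcal E\,d\xi\le CJ^2/R+C\sum_{N\ge J}\omega_N .
\]
The last sum tends to zero uniformly as $J\to\infty$, by tightness.
\end{proof}

\subsection{Control of the phase}
Let $O=(0,0)$. For $\eta\ge1$ and $|t|\le T$, define
\[
 \ell(X,\zeta)=\log\frac{e^{i\theta(X,\zeta)}\psi_{-,2}(X,\zeta)}
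 {\psi_{-,2}(O,\zeta)},
\]
using the branch that is continuous in $X$ and vanishes at $O$. For each
solution, $\ell(X,\cdot)$ is analytic and tends to zero at infinity. From
\eqref{lax} and the Riccati equation,
\begin{equation}\label{ell}
 \kappa\ell_x=\bar qm,\qquad
 \kappa\ell_t=-\frac i2(\bar qm)_x-\zeta\bar qm+i|q|^2
 -\frac{i\kappa}2\bar q^2m^2 .
\end{equation}

\begin{lemma}\label{l:phase}
Uniformly on $\mathcal K$, we have
$\int_{-T}^T\int_{-1/2}^{1/2}|q|^2\,dx\,dt\le C$ and
\[
 \lim_{N\to\infty}\ \sup_{|t|\le T}|\Im\ell(t,0,iN)|=0 .
\]
\end{lemma}

\begin{proof}
Take $0\le\varphi\in C_c^\infty((-1,1))$ with integral one and positive on
$[-\frac12,\frac12]$. Put $\Theta(t,\zeta)=\int\varphi\Re(\bar qm)\,dx$. The
Riccati equation gives
\begin{equation}\label{density}
 \Re(\bar qm)=\frac{\eta|m|^2}{1-\kappa|m|^2}
 -\frac\kappa2\partial_x\log(1-\kappa|m|^2).
\end{equation}
Thus $\int_{-T}^T|\Theta(t,\xi+2i)|\,dt\le C\mathcal E(\xi)$. Since $\Theta$
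is bounded and harmonic in $\zeta$,
\[
 N\Theta(t,iN)=\frac1\pi\int_\R
 \frac{N(N-2)}{\xi^2+(N-2)^2}\,\Theta(t,\xi+2i)\,d\xi .
\]
For a Schwartz potential, $Nm(iN)\to q$ uniformly in $x$. Letting
$N\to\infty$, we find that
$\int\varphi|q|^2dx=\pi^{-1}\int\Theta(t,\xi+2i)\,d\xi$ for almost every $t$.
Lemma~\ref{l:smooth} now gives $\iint\varphi|q|^2\le C$ and, uniformly on
$\mathcal K$,
\begin{equation}\label{defect}
 \int_{-T}^T\Bigl|\int\varphi|q|^2\,dx-N\Theta(t,iN)\Bigr|\,dt
 \longrightarrow0 .
\end{equation}

At $\zeta=iN$, Lemma~\ref{l:small} gives $\mn m1+\mn{\bar qm}p\le CN^{-1/p}$.
Hence \eqref{ell} implies
\[
 \kappa\frac d{dt}\int\varphi\Im\ell\,dx
 =\int\varphi|q|^2\,dx-N\Theta(t,iN)
 +O\Bigl(N^{-1/p}+N^{-2/p}\int\varphi|q|^2\,dx\Bigr).
\]
By \eqref{mu} and \eqref{ell}, $\ell(t,x,iN)-\ell(t,0,iN)=O(N^{-1/p})$ for
$|x|\le1$. Since $\ell(O)=0$, integration in time and \eqref{defect} complete
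the proof.
\end{proof}

\subsection{Uniqueness of the limit}\label{s:unique}
\begin{proposition}\label{p:limit}
Let $(q_0^\nu)$ be a tight sequence of Schwartz data that converges in $\D$,
and let $t_\nu\to t$. Then $q^\nu(t_\nu)$ converges in $\D$.
\end{proposition}

\begin{proof}
We assume \eqref{allsmall}, with $|t_\nu|\le T$. By compactness, it suffices
to show that two subsequential limits $v$ and $\tilde v$ coincide. By
Lemma~\ref{l:small}(i) and translation invariance, it is enough to prove that
$m[v]=m[\tilde v]$ at $x=0$.

\smallskip\noindent\textit{Factorization.}
Put $\mathsf M=\left(\begin{smallmatrix}1&m\\n&1\end{smallmatrix}\right)$. The
columns of $\mathsf M$ are multiples of $\psi_\pm$, and $\det Y=1$. Thus, for
$\eta\ge1$,
\begin{equation}\label{factor}
 Y(X,O)=\mathsf M(X)\,
 \diag\Bigl(\frac{\det\mathsf M(O)}{\det\mathsf M(X)}e^{i\theta-\ell},\
 e^{\ell-i\theta}\Bigr)\,\mathsf M(O)^{-1} .
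\end{equation}
In particular, by Lemma~\ref{l:small}(ii) and \eqref{ell}, the matrices
$Y^\nu((0,y),O;\zeta)$ converge along the full sequence, locally uniformly
in $y$.

\smallskip\noindent\textit{Passage to the limit.}
Let $X^\nu=(t_\nu,0)$, $Y^\nu=Y^\nu(X^\nu,O)$ and $\ell^\nu=\ell^\nu(X^\nu)$.
Proposition~\ref{p:prop} with $k=0$ gives
$\log\norm{Y^\nu}\le C(1+|\xi|)$ for $|\eta|\le1$. The same proposition with
$k=\xi$ shows that $|\psi_-|$ has comparable values at $X^\nu$ and
$(0,-\xi t_\nu)$ when $\zeta=\xi+i$. Combining this with \eqref{growth}, we
get
\begin{equation}\label{reell}
 |\Re\ell^\nu(\xi+i)|\le C\bigl(1+|\xi|\,\mu_{q_0^\nu}(\xi)^2\bigr).
\end{equation}
Each $\Re\ell^\nu$ is the Poisson integral of these boundary values. By
\eqref{mu} and H\"older's inequality, the integrals of the right side of
\eqref{reell} against $\br\xi^{-2}d\xi$ have uniformly small tails. It follows
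from \eqref{factor} and \eqref{sym} that $Y^\nu$ is locally bounded on $\C$.

After refining the two subsequences, $Y^\nu$ converges along them to entire
functions $Y$ and $\tilde Y$. The matrices $\mathsf M^\nu(X^\nu)$ converge to
the matrices $\mathsf M$ and $\tilde{\mathsf M}$ of $v$ and $\tilde v$ at
$x=0$. By \eqref{factor}, $e^{\ell^\nu}$ converges on $\eta\ge1$ to
nonvanishing functions $g$ and $\tilde g$. The uniform tail estimate shows
that $\log|g|$ and $\log|\tilde g|$ are still the Poisson integrals of their
values on $\eta=1$. The entire function $E=\tilde YY^{-1}$ satisfies
\begin{equation}\label{E}
 E=\tilde{\mathsf M}\,
 \diag\Bigl(\frac{\det\mathsf M}{\det\tilde{\mathsf M}}\,\frac g{\tilde g},\
 \frac{\tilde g}g\Bigr)\,\mathsf M^{-1},\qquad\eta\ge1 .
\end{equation}

\smallskip\noindent\textit{Liouville's theorem.}
For $\zeta=k+i$, write
\[
 Y^\nu=Y^\nu\bigl(X^\nu,(0,-kt_\nu)\bigr)\,Y^\nu\bigl((0,-kt_\nu),O\bigr).
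\]
The first factor and its inverse are bounded uniformly in $k$ and $\nu$, by
\eqref{key}. The second has the same limit along both subsequences and cancels
in $E$. Hence $E$ is bounded on $\eta=1$. By \eqref{E},
$\log|\tilde g/g|$ is bounded on this line. The Poisson representation bounds
it for $\eta\ge1$, so $E$ is bounded there too. By \eqref{sym}, $E$ is bounded
for $\eta\le-1$. In the remaining strip $\log\norm E\le C(1+|\xi|)$, and the
Phragm\'en--Lindel\"of principle applies. Thus $E$ is constant.

Let $\zeta=iN$ and $N\to\infty$ in \eqref{E}. Since
$\mathsf M,\tilde{\mathsf M}\to I$, the matrix $E$ is diagonal and
$E_{22}=\lim(\tilde g/g)(iN)$. Lemma~\ref{l:phase} shows that $E_{22}>0$.
By \eqref{sym}, $E_{11}=\overline{E_{22}}$, and $\det E=1$ forces $E=I$. Now
\eqref{E} shows that the columns of $\mathsf M$ and $\tilde{\mathsf M}$ are
parallel. Therefore $m[v]=m[\tilde v]$ at $x=0$.
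\end{proof}

\subsection{Proofs of the theorems}
\begin{proof}[Proof of Theorem~\ref{t:rough}]
Take a Schwartz function $\varphi$ with $\varphi(0)=1$ and $\widehat\varphi$
supported in $[-\frac14,\frac14]$. For dyadic $r$, put
$f^{(r)}=\varphi(\cdot/r)P_{\le r}f$. These functions are Schwartz and
converge to $f$ in $\D$. They satisfy $\|f^{(r)}\|_\ul\le C\norm f_\ul$ and
\[
 \|\Box_kf^{(r)}\|_\infty\le C\sum_{|l-k|\le2}\norm{\Box_lf}_\infty,\qquad
 \|P_Nf^{(r)}\|_\ul\le C\sum_{N/4\le M\le4N}\norm{P_Mf}_\ul\quad(N\ge8).
\]
So this regularization preserves tightness and uniform tails. For
$f\in\mathcal Q$ define $\Phi_tf=\lim_r\Phi_tf^{(r)}$. The limit exists by
Proposition~\ref{p:limit}, and \eqref{stab} leaves no other choice.

The limit of a tight sequence lies in $\mathcal Q$ by lower semicontinuity.
Interlacing two sequences in Proposition~\ref{p:limit} proves \eqref{stab}
for Schwartz $f_\nu$. For general $f_\nu$, choose $r_\nu$ so that
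$f_\nu^{(r_\nu)}$ and $\Phi_{t_\nu}f_\nu^{(r_\nu)}$ are within $1/\nu$ of
$f_\nu$ and $\Phi_{t_\nu}f_\nu$, in a metric for the $\D$ topology on a
suitable ball. Then apply the Schwartz case. The maps $\Phi_t$ commute with
translations. By lower semicontinuity they inherit both assertions of
Theorem~\ref{t:bound}, with a larger $C_p$. The local $L^2$ bound follows from
Lemma~\ref{l:phase}, translation and scaling.

We next prove that
\begin{equation}\label{normcont}
 (f_\nu)\text{ tight},\quad\mn{f_\nu-f}p\to0,\quad t_\nu\to t
 \quad\Longrightarrow\quad\mn{\Phi_{t_\nu}f_\nu-\Phi_tf}p\to0
\end{equation}
for $f\in M_{\infty,p}$. The solutions have uniform tails. If
\eqref{normcont} failed, there would be an integer $k$ and points $x_\nu$ such
that $\Box_k(\Phi_{t_\nu}f_\nu-\Phi_tf)(x_\nu)$ stays away from zero along a
subsequence. The sequences $f_\nu(\cdot+x_\nu)$ and $f(\cdot+x_\nu)$ are
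tight, and along a further subsequence they have a common limit in $\D$.
This contradicts \eqref{stab}. Taking $f_\nu=f$ in \eqref{normcont} gives
$q\in C(\R;M_{\infty,p})$. The last assertion of the theorem is part of the
next proof.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{t:gwp}]
Let $p\le2$. By \eqref{HY},
$\norm{P_Nf}_\ul^2\le C\sum_{N/4\le|k|\le4N}\norm{\Box_kf}_\infty^2$ for
$N\ge8$. Thus every subset of $M_{\infty,p}$ with uniform tails is tight. In
particular, $M_{\infty,p}\subset\mathcal Q$, and \eqref{normcont} gives joint
continuity of $\Phi_t$ on $M_{\infty,p}$. The sequence $\Phi_tf^{(r)}$ has
uniform tails and converges to $\Phi_tf$ in $\D$. Hence \eqref{stab} carries
the group law over from Schwartz data.

By \eqref{HY}, the uniform tails and the local convergence of each block,
$\Phi_tf^{(r)}\to\Phi_tf$ in $C([-T,T];L^{p'}_{\rm loc})$. If $p\le3/2$, then
$p'\ge3$, and we may pass to the limit in \eqref{nls}. This proves (iii).

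For $p=1$ the convergence is bounded and locally uniform. Testing Duhamel's
formula against Schwartz functions shows that $\Phi_tq_0$ is a mild solution
in $C(\R;M_{\infty,1})$. We now use the standard local theory
\cite[Section~5.4]{KWXZ}. The free group is strongly continuous on
$M^s_{\infty,1}$, the equation is locally well posed there with a lifespan
depending only on the norm, and
\[
 \norm{|f|^2f}_{M^s_{\infty,1}}\le C_s\mn f1^2\norm f_{M^s_{\infty,1}} .
\]
With \eqref{bound} and Gronwall's inequality, this bounds the
$M^s_{\infty,1}$ norm on finite time intervals. Uniqueness and Lipschitz
dependence follow from the algebra property and Gronwall's inequality. This
proves (i). Finally, $M_{\infty,1}$ is dense in $M_{\infty,p}$, so the
extension in (ii) is unique.
\end{proof}

\subsection{Sharpness}
\begin{proof}[Proof of Proposition~\ref{p:sharp}]
For (i) we use a theorem of Molinet \cite[Theorem~1.1]{M}. In our
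normalization it states the following. Suppose that $f_\nu\rightharpoonup f$
in $L^2(\R/2\pi\Z)$ and that the mean of $|f_\nu|^2-|f|^2$ tends to $\gamma$.
Then $\Phi_tf_\nu\rightharpoonup e^{-2i\kappa\gamma t}\Phi_tf$. Take
\[
 f_\nu=1+\nu^{-1/2}\sum_{\nu<k\le2\nu}e^{ikx}.
\]
Then $\mn{f_\nu-1}p=\nu^{1/p-1/2}\to0$, while $\gamma=1$. Thus
$\Phi_tf_\nu\rightharpoonup e^{-2i\kappa t}\Phi_t1\ne\Phi_t1$.

For (ii) we use the self-similar solution familiar from \cite{BV,KPV},
\[
 q_*(t,x)=(1-t)^{-1/2}
 \exp\Bigl(-\frac{ix^2}{2(1-t)}+i\kappa\log(1-t)\Bigr),\qquad t<1 .
\]
As $t\uparrow1$, the function $e^{-i\kappa\log(1-t)}q_*(t)$ tends to a nonzero
multiple of the Dirac mass. Hence $q_*(t)$ has no limit in $\D$.

Take $\varphi\in C_c^\infty(\R;[0,1])$ equal to one near $0$. Put
$\varphi_\nu=\varphi(\cdot/\nu)$ and $q_0^\nu=\varphi_\nu e^{-ix^2/2}$, and
write
\[
 q^\nu(t,x)=(1-t)^{-1/2}e^{-ix^2/(2(1-t))}v(\tau,y),\qquad
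 \tau=\frac t{1-t},\quad y=\frac x{1-t}.
\]
Then $iv_\tau=-\frac12v_{yy}+\kappa(1+\tau)^{-1}|v|^2v$ and
$v(0)=\varphi_\nu$. On bounded $\tau$ intervals, the function
$w=\varphi_\nu\exp(-i\kappa\varphi_\nu^2\log(1+\tau))$ is bounded in
$W^{1,\infty}$ and solves this equation up to the error $\frac12w_{yy}$, which
is $O(\nu^{-3/2})$ in $H^1$. Thus $u=v-w$ satisfies $u(0)=0$ and
\[
 \frac d{d\tau}\norm u_{H^1}\le
 C(1+\norm u_{H^1}^2)\norm u_{H^1}+C\nu^{-3/2},
\]
so $\norm u_{H^1}\to0$ uniformly on such intervals. It follows that
$q^\nu\to q_*$ locally uniformly on $[0,1)\times\R$. A subsequential limit in
$C([0,1];\D)$ would extend $q_*$ continuously to $t=1$, which is impossible.
\end{proof}

\end{document}
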